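\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\def\smallsection#1{\smallskip\noindent\textbf{#1}.}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\rr}{\mathbb R}
\newcommand{\cc}{\mathbb C}
\newcommand{\hh}{\mathbb H}
\newcommand{\sph}{\mathbb S}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Bd}{Bd}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[Spectral gaps on complex hyperbolic manifolds]{Spectral gaps on convex cocompact\\ complex hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every convex cocompact complex hyperbolic manifold of infinite volume has an essential spectral gap, for the Laplacian and for the geodesic flow. The previous result for the Laplacian required the limit set to contain no complex circle. Horocyclic operators turn resonant states into equivariant distributions on the limit set. We exclude these at high frequency by combining uncertainty principles in the fast and in the slow directions of the flow.
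\end{abstract}

\maketitle
\addtocounter{section}{1}

Let $\hh$ be the complex hyperbolic space of complex dimension $n\geq2$, with sectional curvatures in $[-4,-1]$. We study the resonances of $M=\Gamma\backslash\hh$, where $\Gamma\subset G=\mathrm{PU}(1,n)$ is nontrivial, torsion free, convex cocompact, and not cocompact. They are the poles of the meromorphic continuation~\cite{EMM} of the resolvent of the positive Laplacian,
$$
R_\Delta(s)=\big(\Delta-s(2n-s)\big)^{-1}:C_c^\infty(M)\to C^\infty(M).
$$
Only finitely many resonances lie in $\{\Re s>n\}$. One says that $M$ has an \emph{essential spectral gap} if this remains true in a larger half-plane.

Cunningham~\cite{Cu} proved that there is such a gap when the limit set $\Lambda$ of $\Gamma$ contains no \emph{chain} (or complex circle), that is, no boundary of a complex geodesic. Our main result removes this hypothesis.

\begin{theo}\label{t:lap}
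For every $M$ as above there is $\beta>0$ such that $R_\Delta(s)$ has only finitely many poles in $\{\Re s>n-\beta\}$.
\end{theo}

\noindent\textbf{Remarks}. (i) If the critical exponent $\delta$ of $\Gamma$ is less than $n$, the theorem follows from the convergence of the Poincar\'e series. A Klein combination of a cocompact lattice of $\mathrm{U}(1,n-1)$ with a loxodromic cyclic group has $\delta\geq 2n-2\geq n$, and its limit set contains chains. Neither that argument nor~\cite{Cu} applies to it.

\noindent(ii) The proof is by contradiction. It gives no value for $\beta$, and we do not claim a resolvent estimate.

The geodesic flow has a gap as well. Let $\mathbf X$ be its generator on $SM$. The \emph{Pollicott--Ruelle resonances} are the poles of the continuation of $(\mathbf X+\lambda)^{-1}:C_c^\infty(SM)\to\mc D'(SM)$, see~\cite{DyGu}.

\begin{theo}\label{t:flow}
For every $M$ as above there is $\beta>0$ such that only finitely many Pollicott--Ruelle resonances lie in $\{\Re\lambda>-n-\beta\}$.
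\end{theo}

We reduce both theorems to the boundary sphere $\sph$ by the method of Dyatlov--Faure--Guillarmou~\cite{DFG}. Horocyclic differentiation moves a resonance to the right, so the last nonzero derivative of a resonant state is horocyclically invariant and descends to $\sph$. To state what has to be proved there, let $\sigma$ be a finite dimensional unitary representation of the stabilizer $K_0\subset G$ of a unit tangent vector. It defines a Hermitian bundle $E_\sigma$ over $\sph$ on which $G$ acts by fiberwise isometries. Denote by $\Bd_\sigma(s)$ the space of continuous functionals $w$ on $C^\infty(\sph;E_\sigma)$ such that
\begin{equation}\label{e:bd}
\supp w\subset\Lambda,\qquad w(f)=w(|\gamma'|^s\gamma^*f)\quad\text{for all }\gamma\in\Gamma,
\end{equation}
where $|\gamma'|$ is the conformal factor of Section~\ref{s:models}.

\begin{theo}\label{t:bd}
For each $\sigma$ there are $\beta,C>0$ such that $\Bd_\sigma(s)=0$ whenever $n-\beta\leq\Re s\leq2n$ and $|\Im s|\geq C$.
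\end{theo}

\smallsection{Previous results}
The passage from resonant states to boundary distributions in~\cite{DFG} concerns compact real hyperbolic manifolds. Guillarmou--Hilgert--Weich~\cite{GHW} and Hadfield~\cite{Ha} extended it to convex cocompact ones.

For real hyperbolic manifolds, Dyatlov--Zahl~\cite{DyZa} reduced the gap to a fractal uncertainty principle. Dyatlov--Zworski~\cite{DyZw} obtained this reduction for surfaces through transfer operators, and Section~\ref{s:transfer} is in the spirit of their argument. Bourgain--Dyatlov~\cite{BoDy} proved the uncertainty principle on the line, and with it the gap for all convex cocompact hyperbolic surfaces. We borrow their ways of linearizing a phase and of multiplying estimates over scales. Cohen~\cite{Co} proved a higher dimensional principle for sets porous on lines, which Tao~\cite[Appendix~A]{Ta} applied to spectral gaps.

The use of the one-dimensional principle along the fast direction of a complex hyperbolic manifold, together with Ratner's theorems, is due to Athreya--Dyatlov--Miller~\cite{ADM}, who studied semiclassical measures. The work closest to ours is~\cite{Cu}, which also gives a resolvent bound under its hypothesis. Our description of the chains in $\Lambda$ is a variant of the finiteness theorem of Lee--Oh~\cite{LeOh}.

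\section{Outline and structure}

Put $h=|\Im s|^{-1}$ and take $\ell=\frac12\log(1/h)$ as the unit of time. The flow expands one direction at rate $2$ and the other $2n-2$ at rate $1$. The uncertainty principle therefore couples times one unit apart in the fast direction, and two units apart in the slow directions.

\subsection{The fast direction}
The chains in $\Lambda$ come from finitely many compact totally geodesic complex submanifolds of $M$. While a geodesic is away from them, its endpoint sees holes of $\Lambda$ in the fast direction. Now fix the times at which it stays near them. During the first half of a stay the possible endpoints look like finitely many points in the fast direction. During the second half they may fill an interval. So the fast direction gives a gain unless first halves are coupled to first halves and second halves to second halves.

This obstruction is real. If $\Lambda$ contains a chain, then its $h^{1/2}$-neighborhood in the boundary metric contains Euclidean balls of radius comparable to $h^{1/2}$, and Gaussians show that it has no uncertainty principle.

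\subsection{The slow directions}
We follow geodesics for an unbounded number of time units and pass to a limiting pattern of stays. If there is no gain at any time, the pattern is forced to be periodic, with almost all time spent in stays. The endpoints then have dimension at most $\frac12$ in the fast direction. At this dimension the triangle inequality in that direction costs nothing. What remains in the slow variables is a set which lies near round spheres at almost all scales, and the curvature of the spheres gives the gain.

\subsection{Structure of the paper}
\begin{itemize}
\item Section~\ref{s:geom} describes the stays.
\item Section~\ref{s:horo} deduces Theorems~\ref{t:lap} and~\ref{t:flow} from Theorem~\ref{t:bd}.
\item Section~\ref{s:transfer} constructs the limiting pattern and proves Theorem~\ref{t:bd}, given five constraints on that pattern.
\item Section~\ref{s:up} proves two Euclidean uncertainty principles, and Section~\ref{s:constraints} derives the constraints.
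\item Appendix~\ref{s:ratner} locates the chains in $\Lambda$.
\end{itemize}

\section{Geometry of the complex hyperbolic space}\label{s:geom}

\subsection{Models}\label{s:models}
Equip $\cc^{1+n}$ with the form $\langle Z,W\rangle=Z_0\overline W_0-\sum_{j\geq1}Z_j\overline W_j$. Points of $\hh$ are vectors with $\langle p,p\rangle=1$, up to phase, and $\cosh d(p,q)=|\langle p,q\rangle|$. Put $o=(1,0)$. The boundary $\sph$ is the unit sphere of $\cc^n$. For $x,y\in\sph$ let
$$
\hat x=(1,x),\qquad \varrho(x,y)=|\langle\hat x,\hat y\rangle|^{1/2},\qquad\Phi(x,y)=\log|\langle\hat x,\hat y\rangle|.
$$
The function $\varrho$ is a metric, and $|x-y|/\sqrt2\leq\varrho(x,y)\leq|x-y|^{1/2}$. We write $B(x,r)$ and $X(r)$ for balls and neighborhoods with respect to $\varrho$, and $B[x,r]$ and $X[r]$ for Euclidean ones. Unless stated otherwise, balls in $\sph$ refer to $\varrho$. The ray from $o$ to $x$ is $c_x(t)=e^{-t}o+\sinh t\,\hat x$. If $\varrho(x,x')=O(e^{-t})$, then $d(c_x(t),c_{x'}(t))=O(1)$.

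For $g\in G$ with $|g|:=d(o,go)>0$, let $x_g,y_g$ be the endpoints of the rays from $o$ through $go$ and $g^{-1}o$. Put $|g'(x)|=|\langle\hat x,g^{-1}o\rangle|^{-1}$. The Jacobian of $g$ on $\sph$ is $|g'|^{2n}$, and the Cartan decomposition gives
\begin{equation}\label{e:contract}
\varrho(gx,gy)^2=|g'(x)||g'(y)|\varrho(x,y)^2,\qquad \varrho(gx,x_g)\varrho(x,y_g)\leq Ce^{-|g|}.
\end{equation}
On $\{\varrho(x,y_g)\geq c\}$, the function $\log|g'|+|g|$ is bounded in $C^\infty$ and all derivatives of the map $g$ are $O(e^{-|g|})$.

At $x=(1,0,\dots,0)$ and $y=(y_1,y_*)$, the components of $d_x\Phi(x,y)$ are, up to signs, $y_*/(1-y_1)$ and $\Im(1-y_1)^{-1}$. This is the Cayley transform of $y$, whose inverse is Lipschitz. Hence
\begin{equation}\label{e:grad}
|d_x\Phi(x,y)-d_x\Phi(x,y')|\geq c|y-y'|,\qquad y,y'\neq x.
\end{equation}
The first component is the \emph{horizontal} gradient, that is, the gradient along the complex tangent space of $\sph$. It is the slope of the complex line through $x$ and $y$, so it determines the chain through these points.

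Two null vectors with $\langle\mathbf e,\mathbf f\rangle=1$ define a \emph{chart}. Identify their orthogonal complement with $\cc^{n-1}$ so that the form there is $-2v\cdot\bar v'$, and represent $x=(v,z)\in\cc^{n-1}\times\rr$ by $\tilde x=\mathbf e+v+(|v|^2+iz)\mathbf f$. Then
\begin{equation}\label{e:chart}
\langle\tilde x,\tilde x'\rangle=|v-v'|^2+i(z-z'-2\Im v\cdot\bar v').
\end{equation}
The vertical lines are the chains through $\mathbf f$, and $z$ is the fast variable. We only use bounded parts of charts from a compact family. There the modulus of~\eqref{e:chart} is $\varrho(x,x')^2$ times smooth positive functions of $x$ and of $x'$.

\subsection{Stays}
A \emph{complex subspace} of $\hh$ means a complete totally geodesic complex submanifold of positive dimension. The following is proved in Appendix~\ref{s:ratner}.

\begin{prop}\label{p:family}
There is a locally finite family $\mc N$ of proper complex subspaces, consisting of finitely many $\Gamma$-orbits and contained in the convex hull of $\Lambda$, such that every arc of a chain contained in $\Lambda$ lies in $\partial N$ for some $N\in\mc N$.
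\end{prop}

For $N\in\mc N$, let $\Pi_N$ be the orthogonal projection onto the complement $N^\perp$ of its linear span. The form is negative definite on $N^\perp$, and we write $|\cdot|$ for the resulting norm. Then $\sinh d(p,N)=|\Pi_Np|$. Put
$$
a(N)=d(o,N),\qquad b(N,x)=-\log|\Pi_N\hat x|.
$$
If $a(N)\leq b(N,x)$, we call $[a(N),b(N,x)]$ a \emph{stay} of $x$. The formula for $c_x$ gives the first property below, and the second follows from it by cocompactness.
\begin{itemize}
\item[(S1)] During the stay, $d(c_x(t),N)\leq1$. Conversely, if $c_x(t_1)$ and $c_x(t_2)$ are at bounded distance from $N$ and $t_2\geq t_1+1$, then $a(N)\leq t_1+C$ and $b(N,x)\geq t_2-C$.
\item[(S2)] The points of a ball of radius $O(e^{-t})$ have stays containing $t$ for only $O(1)$ subspaces $N$.
\end{itemize}
For a geodesic $c(t)=p\cosh t+\xi\sinh t$ define
$$
\phi(p,\xi)=\min\Big(1,\ \inf_{N\in\mc N}\big(|\Pi_N(p-\xi)|+|\Pi_N(p+\xi)|\big)\Big).
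$$
This is a $\Gamma$-invariant uniformly continuous function on $S\hh$. Let $\phi_x(t)$ be its value along $c_x$. Since $c_x+\dot c_x=e^t\hat x$ and $c_x-\dot c_x=e^{-t}(2o-\hat x)$, we have:
\begin{itemize}
\item[(S3)] On a stay $[a,b]$, $\phi_x(t)\leq2(e^{a-t}+e^{t-b})$. If $t\geq1$ lies in no stay of length at least $L\geq2$, then $\phi_x(t)\geq e^{-L}$.
\end{itemize}

\begin{lemm}\label{l:tube}
Let $a=a(N)$ be large enough and $b\geq a$. In a chart, the set $\{b(N,x)\geq b\}$ is contained in
\begin{equation}\label{e:tube}
\big\{\big||v-v_0|-r_0\big|\leq Ce^{-b},\quad|z-z_0-2\Im v\cdot\bar v_0|\leq Ce^{-a-b}\big\}
\end{equation}
for some $v_0,z_0$ and $r_0\leq Ce^{-a}$. The same holds for its $e^{-b}$-neighborhood, with a larger $C$.
\end{lemm}
\begin{proof}
Up to phase, $u=\Pi_No/|\Pi_No|$ equals $(\sinh a,\cosh a\,x_N)$ with $x_N\in\sph$. A point of our set satisfies $|\langle\hat x,u\rangle|\leq e^{-b}$, so $\varrho(x,x_N)\leq Ce^{-a}$. Thus $x_N$ is away from the point at infinity, and $\mu=\langle u,\mathbf f\rangle$ has modulus comparable to $e^a$. Write $u=\mu(\mathbf e+v_0+(|v_0|^2+iz_0-r_0^2)\mathbf f)$. The equation $\langle u,u\rangle=-1$ gives $r_0^2=1/(2|\mu|^2)$, and
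$$
\langle\tilde x,u\rangle=\bar\mu\big(|v-v_0|^2-r_0^2+i(z-z_0-2\Im v\cdot\bar v_0)\big).
$$
This proves~\eqref{e:tube}. The values of $z-2\Im v\cdot\bar v_0$ at $x$ and $x'$ differ by $\Im\langle\tilde x,\tilde x'\rangle+2\Im\big((v-v')\cdot\overline{(v'-v_0)}\big)$, which gives the last claim.
\end{proof}

\begin{lemm}\label{l:holes}
For each $\theta>0$ there is $\nu>0$ with the following property. If $t\geq1/\nu$, $\varrho(x,\Lambda)\leq e^{-t}$ and $\phi_x(t)\geq\theta$, and $x=(v,z)$ in a chart, then some point $(v,z+\zeta)$ with $e^{-2t}\leq\zeta\leq2e^{-2t}$ has distance at least $\nu e^{-t}$ from $\Lambda$.
\end{lemm}
\begin{proof}
Take counterexamples with $\nu_j\to0$. Let $g_j\in G$ map a fixed chart to the given chart, recentered at $x_j$ and dilated by $e^{-t_j}$. The points $g_jo$ are at bounded distance from the convex hull of $\Lambda$. So, along a subsequence, $\gamma_jg_j\to g$ for some $\gamma_j\in\Gamma$. Then $\Lambda$ contains the arc $g(\{0\}\times[1,2])$, and some $N\in\mc N$ contains the geodesic from $g\infty$ to $g0$. The geodesic from $\infty$ to $x_j$ is exponentially asymptotic to $c_{x_j}$ and $t_j\to\infty$. Using the subspaces $\gamma_j^{-1}N$ we get $\phi_{x_j}(t_j)\to0$, a contradiction.
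\end{proof}

\subsection{Itineraries}\label{s:itin}
Fix a window $[t_-,t_+]$ with integer endpoints and length $T$, where $t_-$ is large enough for Lemma~\ref{l:tube}. A \emph{block} of $x$ is an interval $[a,b]$ with integer endpoints such that $a=\lceil a(N)\rceil<b\leq b(N,x)$ for some $N$. An \emph{itinerary} of $x$ is a set of its blocks in the window with disjoint interiors. The remaining times of the window are \emph{free}.

Let $2\leq L\leq T$. Among the stays of length at least $L$ which start in the window, take a minimal subfamily with the same union. No point is in three of them. Cut each at $t_+$ and at the start of the next, and round its endpoints inwards. We call the result the \emph{$L$-itinerary} of $x$. It has $O(T/L)$ blocks and covers the part of these stays inside the window, up to measure $O(T/L)$. The number of possible $L$-itineraries is at most
\begin{equation}\label{e:entropy}
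\exp(CTL^{-1}\log L).
\end{equation}

\begin{lemm}\label{l:sections}
Work in a chart. Let $E$ lie in a ball of radius $e^{-t_-}$, and let its points have a common itinerary with $J$ blocks and free length $F$. Then $E$ is a union of at most $C^{J+1}e^{T+F}$ sets $E'$, called \emph{sections}, with these properties.
\begin{enumerate}
\item The part of $E'$ over any $v$-ball of radius $e^{-t_+}$ is covered by $C$ balls of radius $e^{-t_+}$.
\item For each block $[a,b]$, the $v$-projection of $E'$ is contained, inside any ball of radius $e^{-a}$, in the $Ce^{-b}$-neighborhood of $C$ spheres of radius at most $Ce^{-a}$.
\end{enumerate}
\end{lemm}
\begin{proof}
Divide the window into blocks and free intervals. To each division point $t$ attach the dyadic $v$-cubes with side in $(e^{-t}/2,e^{-t}]$. We split $E$ successively so that, over each cube attached to $t$, each piece lies in one ball of radius $e^{-t}$.

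Suppose this holds at $a$, and let $[a,b]$ be the next interval. Over a cube attached to $b$, a piece lies within $Ce^{-b}$ of a vertical segment of length $Ce^{-2a}$. If $[a,b]$ is a block, then (S2) and Lemma~\ref{l:tube} replace this segment by $O(1)$ segments of length $Ce^{-a-b}$. So the piece is covered over this cube by $Ce^{2(b-a)}$ balls of radius $e^{-b}$, and by $Ce^{b-a}$ in the case of a block. Number these balls over each cube and collect the parts with equal numbers. The counts multiply to give the bound, and (1) holds by construction. Property (2) follows from (S2) and Lemma~\ref{l:tube}.
\end{proof}

\section{Horocyclic operators and resonances}\label{s:horo}

We use the following consequence of~\cite[Theorems~1 and~2]{DyGu}, applied over strictly convex neighborhoods of the convex core. Let $\mathbf X$ act by a unitary lift on a Hermitian bundle over $SM$. Then $(\mathbf X+\lambda)^{-1}$ is holomorphic for $\Re\lambda>0$ and continues meromorphically to $\cc$. A number $\lambda$ is a pole if and only if there is a \emph{resonant state}: a nonzero distribution $u$ with $(\mathbf X+\lambda)u=0$, supported on the geodesics trapped in the past, whose wavefront set is conormal to the weak unstable foliation.

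\begin{lemm}\label{l:ladder}
There are representations $\sigma_m$, $m\geq0$, such that for each Pollicott--Ruelle resonance $\lambda$ we have $\Bd_{\sigma_m}(\lambda+m+2n)\neq0$ for some integer $0\leq m\leq-\Re\lambda$.
\end{lemm}
\begin{proof}
We adapt~\cite[Section~5.2]{DFG}. The unstable horospherical algebra is $\mathfrak n=\mathfrak n_1\oplus\mathfrak n_2$, with $[\mathbf X,U]=-jU$ for $U\in\mathfrak n_j$. Let $\mc U_m$ be the subspace of its enveloping algebra on which $\operatorname{ad}\mathbf X=-m$. It is a finite dimensional representation $\sigma_m$ of $K_0$.

Lift a scalar resonant state $u$ to $\Gamma\backslash G$. The map $u_m:P\mapsto Pu$, $P\in\mc U_m$, is a distributional section of the bundle over $SM$ associated to $\mc U_m^*$. It satisfies $(\mathbf X+\lambda+m)u_m=0$ and inherits the conditions on the support and the wavefront set. Hence $u_m=0$ for $m>-\Re\lambda$. Take the largest $m$ with $u_m\neq0$. Then $\mathfrak n$ annihilates $u_m$.

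So $u_m$, lifted to $G$, is right equivariant under the stabilizer of a boundary point. It therefore has the form $|\langle p,\hat x\rangle|^{-\lambda-m}w(x)$, where $p$ is the base point, $x$ is the backward endpoint, and $w$ is a distributional section of $E_{\sigma_m}^*$. The support condition gives $\supp w\subset\Lambda$. Invariance under $\Gamma$ gives $\gamma^*w=|\gamma'|^{\lambda+m}w$. After a change of variables this is~\eqref{e:bd} with $s=\lambda+m+2n$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:lap} and~\ref{t:flow}, given Theorem~\ref{t:bd}]
Apply Theorem~\ref{t:bd} to $\sigma_0,\dots,\sigma_n$, with a common $\beta<1$. By Lemma~\ref{l:ladder} the resonances in $\{\Re\lambda>-n-\beta\}$ form a bounded set, which proves Theorem~\ref{t:flow}.

Up to a constant, the Green function of $\hh$ at distance $t$ is
$$
G_s(t)=\frac{\Gamma(s/2)^2}{\Gamma(s-n+1)}(\cosh t)^{-s}\,{}_2F_1\big(\tfrac s2,\tfrac s2;s-n+1;\cosh^{-2}t\big).
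$$
With $\pi:SM\to M$ the projection, polar coordinates give for large $\Re s$
$$
R_\Delta(s)=C\int_0^\infty G_s(t)\sinh^{2n-1}t\,\cosh t\ \pi_*e^{-t\mathbf X}\pi^*\,dt.
$$
The scalar factor is bounded near $t=0$. At infinity it has an expansion in the functions $e^{-(s-2n+2j)t}$, $j\geq0$, with meromorphic coefficients $b_j(s)$ having only real poles. So in $\{\Re s>0\}$ the operator $R_\Delta(s)$ differs from $C\sum_{j<n}b_j(s)\pi_*(\mathbf X+s-2n+2j)^{-1}\pi^*$ by a family with only real poles. If $s$ is a nonreal pole, then some $s-2n+2j$ is a Pollicott--Ruelle resonance. Theorem~\ref{t:lap} follows.
\end{proof}

\section{Transfer operators}\label{s:transfer}

Suppose that Theorem~\ref{t:bd} fails. After complex conjugation if needed, there is a sequence of nonzero $w\in\Bd_\sigma(s)$ with
$$
h=(\Im s)^{-1}\to0^+,\qquad n-o(1)\leq\Re s\leq2n.
$$
All limits are taken along this sequence or a subsequence. Put $\ell=\frac12\log(1/h)$ and $s_0=n+i/h$. We write $A\lessapprox B$ if $A\leq h^{-o(1)}B$, and call $O(h^\infty)$ quantities \emph{negligible}. Unmarked norms are $L^2$ norms.

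A sequence of functions $f$ on $\sph$ is \emph{bounded} if $\|f\|_{H_h^J}\lessapprox1$ for every $J$, where $H_h^J$ is the Sobolev space defined with the derivatives $h\partial$. By interpolation,
\begin{equation}\label{e:interp}
\text{if $f$ is bounded and $\|f\|\leq h^\beta$, then $h^{-\beta}f$ is bounded.}
\end{equation}

\subsection{Definition and properties}
Embed $E_\sigma$ in a trivial Hermitian bundle, equivariantly under the stabilizer of $o$, and extend $w$ by orthogonal projection. Then $\gamma^*f$ becomes a matrix function times $f\circ\gamma$. By the Cartan decomposition, these matrix functions are uniformly bounded in $C^\infty$ away from $y_\gamma$.

For large $t$ let $W_t=\{\gamma\in\Gamma:||\gamma|-t|\leq C\}$. Put $\psi_\gamma(x)=\psi(e^{-t}|\langle\gamma o,\hat x\rangle|^{-1})$, where $\psi$ is smooth, vanishes near $0$, and equals $1$ outside a small neighborhood of $0$. By convex cocompactness, for suitable $C$ and $\psi$ the sets $\{\psi_\gamma=1\}$, $\gamma\in W_t$, cover a neighborhood of $\Lambda$, and the supports have bounded overlap. Order $W_t$ and apply~\eqref{e:bd} to each member of the partition of unity $\psi_\gamma\prod_{\tilde\gamma<\gamma}(1-\psi_{\tilde\gamma})$. This gives
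\begin{equation}\label{e:L}
w(f)=w(\mc L_tf),\qquad\mc L_tf=\sum_{\gamma\in W_t}a_\gamma|\gamma'|^sf\circ\gamma.
\end{equation}
The amplitudes $a_\gamma$ are bounded in $C^\infty$ and supported in $\{\varrho(x,y_\gamma)\geq c_0\}$, uniformly in $t$ and $\gamma$.

Each $w$ has some finite order $J$. Since $|W_t|\leq Ce^{2nt}$, \eqref{e:L} gives $|w(f)|\leq C_we^{2nt}\sum_{j\leq J}e^{-jt}\|f\|_{C^j}$. Applying this to Littlewood--Paley pieces of frequency $e^t$, we see that every $w$ has order at most $2n+1$.

From now on $k=2\lfloor\sqrt\ell\rfloor$ and $\mc L=\mc L_{\ell/k}$, and the elements of $W_{\ell/k}$ are \emph{letters}. A word $g=\gamma_1\cdots\gamma_q$ is \emph{admissible} if $\varrho(y_{\gamma_i},x_{\gamma_{i+1}})\geq c_0/4$ for all $i$. The broken geodesic through the points $\gamma_1\cdots\gamma_io$ then has long sides and angles bounded below. So it stays within a fixed distance $C_0$ of the geodesic joining its ends, and $|g|=q\ell/k+O(q)$. By~\eqref{e:contract}, the words which contribute to $\mc L^q$ are admissible, even with $c_0/2$ in place of $c_0/4$.

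Let $q=tk$ with $t$ bounded. The term of $\mc L^q$ given by a word has the form
\begin{equation}\label{e:term}
a_g|g'|^{s_0}f\circ g,\qquad|\partial^\alpha a_g|\lessapprox1,\qquad\supp a_g\subset\{\varrho(x,y_g)\geq c_0/2\}.
\end{equation}
Any ball of radius $e^{-t\ell}=h^{t/2}$ contains $x_g$ for $\lessapprox1$ admissible words, since their vertices follow one of $\lessapprox1$ geodesics and this leaves $C^q$ choices. The same holds for $y_g$.

\begin{lemm}\label{l:test}
For each fixed integer $m\geq1$ there is a bounded $f$ with $\|\mc L^{2mk}f\|\gtrapprox1$.
\end{lemm}
\begin{proof}
Put $\mc M=\mc L^{2mk}$. If the lemma fails, a diagonal argument gives $J$, $\beta>0$ and a subsequence on which $\|\mc Mf\|\leq h^\beta\|f\|_{H_h^J}$ for all $f$. The maps $g$ in $\mc M$ have derivatives $O(h^{1/2})$ on the supports of their amplitudes. By the chain rule and interpolation, there is $C_1$ such that for each $K$ and small $h$
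$$
\|\mc Mf\|_{H_h^K}\leq h^{-C_1}\big(\|f\|+h^{K/2}\|f\|_{H_h^K}\big).
$$
Put $\|f\|_*=\|f\|+h^{C_1+1}\|f\|_{H_h^K}$. For large $K$ the two estimates give
$$
\|\mc Mf\|_*\leq C\big(h^{\beta-(C_1+1)J/K}+h\big)\|f\|_*\leq\tfrac12\|f\|_*.
$$
For large $K$ every $w$ is continuous in this norm. As $w\circ\mc M=w$, we get $w=0$, a contradiction.
\end{proof}

\subsection{The intertwining operator}
Define, by analytic continuation in the exponent,
$$
\mc Sf(y)=c_h\int_\sph|\langle\hat x,\hat y\rangle|^{-\bar s_0}f(x)\,dx.
$$
Put $\alpha=\bar s_0/2$. On spherical harmonics of bidegree $(p,q)$ the integral acts by a constant depending only on $n$ times
$$
\frac{\Gamma(n-2\alpha)}{\Gamma(\alpha)^2}\cdot\frac{\Gamma(p+\alpha)\Gamma(q+\alpha)}{\Gamma(p+n-\alpha)\Gamma(q+n-\alpha)},
$$
see~\cite{JoWa}. As $n-\alpha=\bar\alpha$, we can choose $c_h$, comparable to $h^{1/2-n}$, so that $\mc S$ is unitary. By~\eqref{e:contract}, $\mc S(|g'|^{s_0}f\circ g)=|g'|^{\bar s_0}(\mc Sf)\circ g$. Put
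$$
\|X,Y\|=\|\one_X\mc S^*\one_Y\|_{L^2\to L^2},\qquad Q_t^\eps(x)=B(x,h^{\min(t,1)/2-\eps})\cap B[x,h^{t/2-\eps}].
$$

\begin{lemm}\label{l:word}
Let $g$ be an admissible word of $tk$ letters, $\frac12\leq t\leq2$. Let $f$ be bounded and let $\eps>0$ be small. There is $0\leq\chi_g\leq1$ supported in $Q_t^\eps(x_g)$ such that $F_g=|g'|^{s_0}(\chi_gf)\circ g$ has these properties:
\begin{enumerate}
\item the term~\eqref{e:term} equals $a_gF_g$;
\item $\mc SF_g$ is negligible outside $B(y_g,h^{t/2-\eps})$;
\item $\mc S(a_gF_g)$ is negligible outside $Q_t^{2\eps}(y_g)$.
\end{enumerate}
\end{lemm}
\begin{proof}
We first claim that, for fixed $\eta>0$,
\begin{equation}\label{e:diag}
\mc Su(y)=O(h^\infty)\quad\text{if $u$ is bounded and }\supp u\subset B[y,h^\eta].
\end{equation}
In a chart centered at $y$, the integral pairs the homogeneous distribution $||v|^2+iz|^{-\bar s_0}$ with a function $\tilde u$ having the same properties as $u$. By homogeneity the pairing is unchanged when we apply $\frac{ih}2(v\cdot\partial_v+2z\partial_z)$ to $\tilde u$, with $v$ in real coordinates. After $j$ applications we have a function vanishing at the origin, with $C^1$ norm $\lessapprox h^{j\eta-C}$. The integral then converges absolutely and~\eqref{e:diag} follows.

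Let $\chi_g$ be the product of a cutoff in the complex variable $\langle\hat x,\hat x_g\rangle$ and a Euclidean cutoff, at the scales defining $Q_t^\eps(x_g)$. Both scales are at least $h$, so $\chi_gf$ is bounded. Property (1) follows from~\eqref{e:contract}. If $y\notin B(y_g,h^{t/2-\eps})$, then $|gy-x_g|\lessapprox h^\eps$. So (2) follows from~\eqref{e:diag} and the intertwining property.

For (3) it now suffices to show that the kernel of $\mc Sa_g\mc S^*$ is negligible at $(y,y')$ when $y'\in B(y_g,h^{t/2-\eps})$ and $|y-y'|\geq h^{1-\eps}$. This kernel is an integral in $x$ with phase $(\Phi(x,y)-\Phi(x,y'))/h$, and we integrate by parts using~\eqref{e:grad}. If $y$ is near $\supp a_g$, then $|y-y'|\geq c$, and we first remove $B[y,h^\eta]$ by~\eqref{e:diag}, with $\eta$ small.
\end{proof}

Let $\mc T$ be a sum of terms~\eqref{e:term} over admissible words of $tk$ letters. Let $\mu_{\rm in}$ and $\mu_{\rm out}$ be the maximal overlaps of the sets $Q_t^\eps(x_g)$ and $Q_t^{2\eps}(y_g)$. Expand $a_g=\sum_pa_{gp}e^{ip\cdot x}$ in Fourier series on a cube containing $\sph$. By (1) and (2), for bounded $f$,
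\begin{equation}\label{e:in}
\mc Tf=\sum_pe^{ip\cdot x}F_p,\qquad F_p=\sum_ga_{gp}F_g,\qquad\sum_p\|F_p\|\lessapprox h^{-C\eps}\mu_{\rm in}^{1/2},
\end{equation}
and $\mc SF_p$ is negligible outside $\bigcup_gB(y_g,h^{t/2-\eps})$, summably in $p$. Indeed, these balls have overlap $\lessapprox h^{-C\eps}$, and $\sum_g\|F_g\|^2\leq\mu_{\rm in}\|f\|^2$. By (3),
\begin{equation}\label{e:out}
\|\mc Tf\|\lessapprox\mu_{\rm out}^{1/2}\|f\|_{L^2(\bigcup_gg(\supp a_g))}+O(h^\infty).
\end{equation}
If $t\leq1$, then $\mu_{\rm in}\lessapprox h^{-C\eps}$, so $\|\mc Tf\|\lessapprox1$. Also, $(h\partial)^\alpha\mc Tf$ is a sum of operators of the same form applied to the derivatives $(h\partial)^{\alpha'}f$. Thus \emph{$\mc T$ preserves boundedness when $\frac12\leq t\leq1$.}

\subsection{The limiting pattern}\label{s:pattern}
Enlarge $C_0$ so that every geodesic whose endpoints are at least $c_0/5$ apart passes within $C_0$ of $o$. Let $\mc F$ be the finite set of $N\in\mc N$ with $d(o,N)\leq C_0+2$. Fix a finite partition of $\sph$ into sets of diameter at most $c_0/10$. The \emph{type} of a letter $\gamma$ consists of:
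\begin{itemize}
\item the members of the partition containing $x_\gamma$ and $y_\gamma$;
\item the set of pairs $(N,N')\in\mc F^2$ with $\gamma N'=N$;
\item the average of $\phi$ on the segment from $o$ to $\gamma o$, rounded to a multiple of $1/k$.
\end{itemize}
Fix $m\geq4$ and index the letters in $\mc L^{2mk}$ by $-mk<i\leq mk$. A \emph{class} of words is obtained by prescribing the type of each letter. There are at most $(Ck)^{2mk}\lessapprox1$ classes. By Lemma~\ref{l:test}, the operator $\mc M$ of some class satisfies $\|\mc Mf\|\gtrapprox1$ for a bounded $f$. All words in this class are admissible, and $\mc M$ is a product of one operator for each index. With the letters ranging over their types, put
$$
X_j=\{x_g:g=\gamma_{j+1}\cdots\gamma_{mk}\},\qquad Y_j=\{y_g:g=\gamma_{1-mk}\cdots\gamma_j\},\qquad|j|\leq(m-1)k.
$$
These two sets are at least $c_0/5$ apart. They lie in $\Lambda(h)$ if $|j|\leq(m-3)k$. Let $\mathfrak m(X)$ be the largest number of balls of radius $h^{3/4}$ needed to cover a set of the form $X\cap B(x,h^{1/2})\cap B[x,h^{3/4}]$.

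\begin{lemm}\label{l:nogain}
For each $\eps>0$, all small $h$, and all $|j|\leq(m-3)k$,
\begin{gather}
\|X_j[h^{1-\eps}],Y_j[h^{1-\eps}]\|\geq h^\eps,\label{e:A}\\
\big(\mathfrak m(X_{j-3k/2})\,\mathfrak m(Y_{j+3k/2})\big)^{1/2}\,\|X_j(h^{3/4-\eps}),Y_j(h^{3/4-\eps})\|\geq h^\eps.\label{e:B}
\end{gather}
\end{lemm}
\begin{proof}
Take any sequence of indices $j$, and $t\in\{\frac32,2\}$. Factor $\mc M=\mc M_+\mc T_+\mc T_-\mc M_-$, where $\mc T_-$ and $\mc T_+$ consist of the $tk$ letters up to and after $j$. Each factor is a product of operators which preserve boundedness. So $F=\mc T_-\mc M_-f$ is bounded, and $\|\mc T_+F\|\gtrapprox1$ by~\eqref{e:interp}. Below we use Lemma~\ref{l:word} with a parameter much smaller than $\eps$.

For $t=2$ we have $\mc T_+F=\mc T_+(\chi F)$, where $\chi$ is a cutoff supported in $X_j[h^{1-\eps}]$ and $\chi F$ is bounded. By~\eqref{e:interp}, $\|\chi F\|\gtrapprox1$. By Lemma~\ref{l:word}(3), $\mc SF$ is negligible outside $Y_j[h^{1-\eps}]$. This gives~\eqref{e:A}.

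For $t=\frac32$, apply~\eqref{e:out} to $\mc T_+$ and~\eqref{e:in} to $\mc T_-$. Up to arbitrarily small powers of $h$, the two overlaps are at most $\mathfrak m(Y_{j+3k/2})$ and $\mathfrak m(X_{j-3k/2})$. This gives~\eqref{e:B}.
\end{proof}

By a diagonal argument we now assume that $m\to\infty$ and that~\eqref{e:A}, \eqref{e:B} hold with $\eps=o(1)$.

For a word in our class put $p_i=\gamma_{1-mk}\cdots\gamma_io$. For $N\in\mc N$, the set of indices with $d(p_i,N)\leq C_0+2$ is an interval, by (S1) and since letters are long. Call it a \emph{run}. The runs, and the subspaces $p_i^{-1}N\in\mc F$ along them, depend only on the class; here $p_i^{-1}$ denotes the inverse of $\gamma_{1-mk}\cdots\gamma_i$. Each index lies in at most $|\mc F|$ runs.

Rescale the indices by $1/k$. Pass to a subsequence on which the endpoints of the runs through each rational time converge in $[-\infty,\infty]$. The nonempty interiors of the limits form a family $\mc I$ of open intervals with overlap at most $|\mc F|$. We may also assume that the step functions given by the averages of $\phi$ converge weakly to some $\phi_\infty\in L^\infty(\rr)$.

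For $t_0\in\rr$, \emph{cutting at $t_0$} means taking $j=\lfloor t_0k\rfloor$, $X=X_j$, $Y=Y_j$. The following hold uniformly in $x\in X$, and also with time reversed and $X,Y$ exchanged.
\begin{itemize}
\item[(P1)] If $(a,b)\in\mc I$ and $b>t_0$, then $x$ has a stay whose endpoints, divided by $\ell$, tend to $\max(a-t_0,0)$ and $b-t_0$. Every limit of rescaled stays which has positive length is of this form.
\item[(P2)] If moreover $a\leq t_0$, the subspace of this stay satisfies $a(N)=o(\ell)$, and $b(N,y)/\ell\to t_0-a$ for all $y\in Y$. If $a<t_0$, then $N$ lies in $\mc F$ and is independent of $x$.
\item[(P3)] For bounded intervals $W\subset[0,\infty)$, we have $\ell^{-1}\int_{\ell W}\phi_x\to\int_{t_0+W}\phi_\infty$.
\end{itemize}
Indeed, $c_x$ passes within $C_0$ of the vertices of the word, so (P1) follows from (S1). So does (P2) if the run contains $j$. If the run starts after $j$, then $d(o,N)>C_0+2$. The geodesic from $y$ to $x$ then has a point near $o$ at distance at least $1$ from $N$. As $|\Pi_N\hat x|\to0$, we get $|\Pi_N\hat y|\geq c$, which gives (P2). Finally, segments with endpoints at bounded distance are close away from their ends, which gives (P3).

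\subsection{Proof of the main theorem}
Let $\mathsf Z=\rr\setminus\bigcup_{I\in\mc I}I$. By (S3), $\phi_\infty=0$ almost everywhere outside $\mathsf Z$. Define the times of approach and of departure by
$$
\mathsf A=\bigcup\big(a,\ a+\tfrac12\min(b-a,1)\big),\qquad\mathsf D=\bigcup\big(b-\tfrac12\min(b-a,1),\ b\big),
$$
the unions being over bounded $(a,b)\in\mc I$. Section~\ref{s:constraints} proves the following.

\begin{theo}\label{t:pattern}
The limiting pattern has these properties.
\begin{enumerate}
\item[(a)] Every interval of $\mc I$ has length at most $2$.
\item[(b)] If $(c,d),(a,b)\in\mc I$ satisfy $0\leq d-a\leq\frac12$, $a-c\geq1$ and $b-d\geq1$, then $a-c=b-d=1$.
\item[(c)] For almost every $t$ with $t\in\mathsf D\cup\mathsf Z$ and $t+1\in\mathsf A\cup\mathsf Z$, both points lie in $\mathsf Z$ and $\phi_\infty(t)=\phi_\infty(t+1)=0$.
\item[(d)] There are no $t_0\in\rr$ and $0<\kappa\leq\frac12$ such that $\mc I$ contains the two intervals of radius $\kappa$ centered at $t_0\pm1$, $\phi_\infty=0$ almost everywhere on $(t_0-1,t_0+1)$, and either $\kappa=\frac12$ or $t_0\pm\kappa\in\mathsf Z$.
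\item[(e)] If $\mc I$ is empty, then $\phi_\infty$ does not vanish almost everywhere.
\end{enumerate}
\end{theo}

\begin{proof}[Proof of Theorem~\ref{t:bd}]
We show that (a)--(e) are incompatible.

\emph{Step 1: every interval has length less than $1$.} Let $(c,d)\in\mc I$ have length at least $1$. By (c), the interval $(d+\frac12,d+1)$ misses the open set $\mathsf A$ and is almost entirely covered by $\mc I$. Each $(a,b)\in\mc I$ meeting it therefore has $a+\frac12\min(b-a,1)\leq d+\frac12$. There are finitely many of these, so one has $b\geq d+1$, and then $a\leq d$.

Iterating, we get $(a_j,b_j)\in\mc I$, $j\geq1$, of length at least $1$, with $a_{j+1}\leq b_j$ and $b_{j+1}\geq b_j+1$. By (a), $a_{j+2}\geq b_j$. Equality would force $b_{j+2}=b_j+2$, contrary to (b). By (c), $a_{j+2}-b_j\notin(0,1)$. Hence
$$
a_{j+2}\geq b_j+1\geq a_{j+1}+1.
$$
The overlaps $o_j=b_j-a_{j+1}\geq0$ thus satisfy $o_j+o_{j+1}\leq1$. Choose $j\geq2$ with $o_j\leq\frac12$. By (b), $b_{j+1}=b_j+1$, so $o_{j+1}=0$. By induction, the intervals are eventually adjacent and of length $1$. This contradicts (d) with $\kappa=\frac12$.

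\emph{Step 2: periodicity.} Now $\mathsf A$ and $\mathsf D$ are the unions of the first and second halves of the intervals. The depth $\mathsf d(t)=\sup_{I\in\mc I}\dist(t,\rr\setminus I)$, taken to be $0$ if $\mc I$ is empty, is bounded and Lipschitz, with zero set $\mathsf Z$. At almost every $t$ one of three cases holds: $\mathsf d'=1$ and $t\in\mathsf A$; $\mathsf d'=-1$ and $t\in\mathsf D$; or $\mathsf d'=0$ and $t\in\mathsf Z$. So (c) gives $\mathsf d'(t+1)\leq\mathsf d'(t)$, and $\mathsf d(t+1)-\mathsf d(t)$ is nonincreasing on $\rr$. Since $\mathsf d$ is bounded, this difference vanishes. Thus $\mathsf Z$ is periodic, and $\phi_\infty=0$ almost everywhere by (c).

\emph{Step 3: the contradiction.} By (e), $\kappa=\max\mathsf d$ is positive. Let it be attained at $t_0$. All intervals have length at most $2\kappa$, so those of radius $\kappa$ centered at $t_0\pm1$ belong to $\mc I$. If an interval contained $t_0+\kappa$, its first half would meet $(t_0,t_0+\kappa)\subset\mathsf D+1$, contrary to (c). So $t_0+\kappa\in\mathsf Z$, and symmetrically $t_0-\kappa\in\mathsf Z$. This contradicts (d).
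\end{proof}

\section{Two uncertainty principles}\label{s:up}

We write $D=-i\partial$. The norm of $\one_X\one_Y(D)$ is unchanged when $X$ or $Y$ is translated. So, covering by translates, we see that multiplying the radius of a neighborhood of $X$ or $Y$ by $A\geq1$ costs at most $CA^C$.

\subsection{Sets porous at some of the scales}
A set $X\subset\rr$ is \emph{$\nu$-porous at $x\in X$ at scale $r$} if there is $x'$ with $r\leq|x'-x|\leq2r$ and $\dist(x',X)\geq\nu r$. The next result extends the theorem of~\cite{BoDy} to sets for which the porous scales depend on the point and may have long gaps.

\begin{prop}\label{p:line}
For $\nu,\theta>0$ there are $C,\beta>0$ with the following property. Let $X,Y\subset\rr$ and $S\subset\{1,\dots,m\}$, with $|S|\geq\theta m$. Suppose that $X$ is $\nu$-porous at each of its points at scale $e^{-j}$ for at least $\frac45|S|$ values $j\in S$, and that the same holds for $Y$ at the scales $e^j$. Then
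$$
\|\one_{X[e^{-m}]}\one_{Y[1]}(D)\|\leq Ce^{-\beta m}.
$$
\end{prop}

We use Beurling's gap theorem~\cite[Section~VII.A.2]{Ko}. It says that a finite measure is zero if its Fourier transform vanishes on an interval and it vanishes itself on disjoint intervals $(a_j,b_j)\subset(0,\infty)$, tending to infinity, with $\sum(b_j-a_j)^2/a_j^2=\infty$. A weak limit argument, of the kind Beurling used in sampling theory, turns this into an estimate at one scale.

\begin{lemm}\label{l:local}
For $\nu,\theta,\eta>0$ there is an integer $K$ with the following property. Let $X$ be $\nu$-porous at scale $1$ at each point of $X'\subset X$. At each point of $Y'\subset Y$ and for each $i\leq K$, let $Y$ be $\nu$-porous at $\theta i$ or more of the scales $1,e,\dots,e^{i-1}$. Then for $u\in L^2(\rr)$
$$
\|\one_{X'[1]}u\|^2+\|\one_{Y'[1]}(D)u\|^2\leq(1+\eta)\|u\|^2+K\big(\|u_1\|^2+\|u_2\|^2\big),
$$
where $u_1=\one_{\rr\setminus X[1/K]}u$ and $u_2=\one_{\rr\setminus Y[1/K]}(D)u$.
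\end{lemm}
\begin{proof}
Let $H_j$ be the normalized Hermite functions. Let $T=T_{p,q}$ be the phase space translation taking $(p,q)$ to the origin. Integrals below are with respect to $dp\,dq/2\pi$, so that $\int|\langle Tu,H_j\rangle|^2=\|u\|^2$. The marginals of $|\langle Tu,H_0\rangle|^2$ are Gaussian smoothings of the position and frequency densities of $u$. So for $R$ depending only on $\eta$, the left-hand side in the lemma is at most
$$
(1+\tfrac\eta2)\|u\|^2+\int_{X'[R]\times Y'[R]}|\langle Tu,H_0\rangle|^2.
$$
Put $\|u\|_*^2=\sum_{j\geq0}(j+2)^{-2}|\langle u,H_j\rangle|^2$. Since $\int\|Tu\|_*^2\leq\|u\|^2$, it suffices to prove on $X'[R]\times Y'[R]$ that
$$
|\langle Tu,H_0\rangle|^2\leq\tfrac\eta2\|Tu\|_*^2+K\big(\|Tu_1\|_*^2+\|Tu_2\|_*^2\big).
$$
Take counterexamples with $K\to\infty$. Translate so that $p=q=0$, and normalize $\langle u,H_0\rangle=1$. Then $\|u\|_*$ is bounded, so a subsequence converges in $\mathcal S'(\rr)$ to some $f\neq0$, while $u_1,u_2\to0$. We may assume that the holes of $X$ and $Y$ given by the hypotheses converge too. Then $f$ vanishes on an interval. For infinitely many $i$, $\hat f$ vanishes on an interval whose length and distance from the origin are both comparable to $e^i$.

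Multiply $f$ by a Schwartz function with small Fourier support and convolve with a test function with small support, keeping it nonzero. We obtain a Schwartz function with the same two properties, contrary to Beurling's theorem.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:line}]
Take $K$ from Lemma~\ref{l:local} for $\nu$, $\theta/10$ and $\eta=1/20$. We may assume $m\geq K$. Let $X_j$ be the set of points at which $X$ is porous at scale $e^{-j}$. Let $Y_j$ be the set of points at which, for each $i\leq K$, $Y$ is porous at $\theta i/10$ or more of the scales $e^j,\dots,e^{j+i-1}$.

Fix $y\in Y$. As in the Pliss lemma, the indices $j\leq m$ with $y\notin Y_j$ are covered, going from left to right, by disjoint intervals $[j,j+i)$ in which porous scales have density below $\theta/10$. These contain at most $\theta(m+K)/10\leq|S|/5$ porous scales. So $y\in Y_j$ for at least $\frac35|S|$ values $j\in S$.

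Write $d_X$ for the distance to $X$. For $j\in S$ put
$$
\alpha_j=K^2\min(1,e^jd_X)-(1-e^jd_{X_j})_+,\qquad\beta_j^0=K^2\min(1,e^{-j}d_Y)-(1-e^{-j}d_{Y_j})_+.
$$
The rescaled lemma gives $\alpha_j+\beta_j^0(D)\geq-1-\eta$. By convolution, approximate $\beta_j^0$ uniformly within $\eta$ by a real function $\beta_j$ such that the kernel of $\beta_j(D)$ is supported in $\{|x-x'|\leq Ce^{-j}\}$. For $j\notin S$ put $\alpha_j=\beta_j=0$.

The function $A_j=\sum_{i\leq j}\alpha_i$ has Lipschitz constant $O(e^j)$. Cut $\rr$ into intervals of length $Ce^{-j}$. Then $\beta_j(D)$ is block tridiagonal, and $A_{j-1}$ varies by $O(1)$ on two adjacent intervals. So conjugation by $e^{\eps A_{j-1}}$ changes $\beta_j(D)$ by $O(\eps)$ in norm, and
$$
e^{-\eps A_j}\big(1-\eps\beta_j(D)\big)e^{\eps A_{j-1}}=1-\eps\big(\alpha_j+\beta_j(D)\big)+O(\eps^2).
$$
For a small fixed $\eps>0$ this has norm at most $e^{\eps(1+3\eta)}$, and it is the identity if $j\notin S$. Multiplying,
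$$
\Big\|e^{-\eps A_m}\prod_j\big(1-\eps\beta_j(D)\big)\Big\|\leq e^{\eps(1+3\eta)|S|}.
$$
On $X[e^{-m}]$ we have $A_m\leq C-\frac45|S|$. On $Y[1]$ we have $\prod_j(1-\eps\beta_j)\geq c\,e^{\eps(3/5-2\eta)|S|}$. The norm in the proposition is therefore at most $Ce^{-\eps(2/5-5\eta)|S|}=Ce^{-3\eps|S|/20}$.
\end{proof}

\subsection{Sets lying near spheres}
Let $d=2n-2$. For spheres $\Sigma,\Sigma'\subset\rr^d$, where $\Sigma$ has radius $r$, we have
\begin{equation}\label{e:bessel}
\|\one_{\Sigma[\omega]}\one_{\Sigma'[\omega']}(D)\|\leq C\big(\omega'^2\omega(r+\omega)\big)^{1/4}.
\end{equation}
This is a case of the radial weighted estimates of~\cite{BRV,CaSo}. To check it, center both spheres at the origin. On each spherical harmonic, the Fourier transform acts up to phase by the kernel $\sqrt{st}J_p(st)$ on $L^2(0,\infty)$, with $p\geq0$ an integer. We have $|J_p(z)|\leq C|z^2-\mu|^{-1/4}$, with $\mu=p^2-\frac14$ for $p\geq1$ by~\cite[Theorem~3]{Kr}, and with $\mu=0$ for $p=0$. For fixed $t$, the integral of $st|s^2t^2-\mu|^{-1/2}$ over $|s-r|\leq\omega$ is at most $C\sqrt{\omega(r+\omega)}$. So~\eqref{e:bessel} holds for the Hilbert--Schmidt norm on each harmonic.

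\begin{prop}\label{p:spheres}
Let $X,Y\subset\rr^d$ each come with a family of subintervals of $[0,m]$ with disjoint interiors. Let $J$ be the total number of intervals, and $F$ the sum of the two uncovered lengths. Assume:
\begin{itemize}
\item for each interval $[a,b]$ of $X$, in each ball of radius $e^{-a}$, the set $X$ lies within $C_1e^{-b}$ of $C_1$ spheres of radius at most $C_1e^{-a}$;
\item for each interval $[a',b']$ of $Y$, in each ball of radius $e^{b'}$, the set $Y$ lies within $C_1e^{a'}$ of $C_1$ spheres of radius at most $C_1e^{b'}$.
\end{itemize}
Then $\|\one_{X[e^{-m}]}\one_{Y[1]}(D)\|\leq C^{J+1}e^{-m/8+F/4}$, with $C$ depending only on $C_1$ and $d$.
\end{prop}
\begin{proof}
Put $\Theta(s,t)=\|\one_{X[e^{-t}]}\one_{Y[e^s]}(D)\|$ for $s\leq t$. Fix a Schwartz function $\psi\geq0$ with compact Fourier support and $\psi\geq1$ on a large ball.

First, $\Theta(s,t')\leq C\Theta(s,t)\Theta(t,t')$ for $s\leq t\leq t'$. To see this, let $A(x)=\sum\psi(e^tx-p)$, summed over the lattice points $p$ within $\sqrt d$ of $e^tX$. Then $A\geq1$ on $X[e^{-t'}]$, and $A$ decays rapidly away from $X$ at scale $e^{-t}$. If $\hat u$ is supported in $Y[e^s]$, then $Au$ has Fourier support in $Y[Ce^t]$ and $\|Au\|\leq C\Theta(s,t)\|u\|$. This proves the claim.

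Next, multiply $u$ by the functions $\psi(e^sx-p)$ and sum the squares of the norms. Doing the same on the Fourier side gives
$$
\Theta(s,t)\leq C\sup_{p,q}\|\one_{X[Ce^{-t}]\cap B[p,Ce^{-s}]}\one_{Y[Ce^s]\cap B[q,Ce^t]}(D)\|.
$$
Let $[s,t]=[a,b]\cap[a',b']$. By~\eqref{e:bessel}, its version with the two sides exchanged, and the trivial bound, we get $\Theta(s,t)\leq Ce^{-g/4}$ with the gain
$$
g=\big(t-s-\min(s-a,\,b'-t)\big)_+.
$$
Fix $[a,b]$, and let $F'$ be the length of its part not covered by intervals of $Y$. Each of its intersections, except possibly the last, has $t=b'$ and gains its full length. Let $p$ be the total length of these, and $q$ the length of the last. Their gains add up to at least
$$
p+(q-p-F')_+=\max(p,q-F')\geq\tfrac12(b-a)-F'.
$$
Sum over $[a,b]$ and use submultiplicativity.
\end{proof}

\section{Constraints on the pattern}\label{s:constraints}

We now prove Theorem~\ref{t:pattern}. In each case a failure of the constraint gives a positive power of $h$ as an upper bound in~\eqref{e:A} or~\eqref{e:B}.

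\subsection{Localization}
All pairs of sets below are a fixed distance apart. On them $\mc S^*$ has kernel $h^{1/2-n}e^{-i\Phi/h}$ times a smooth function. We will repeatedly remove factors which are bounded in $C^\infty$ on a product of rescaled boxes. By Fourier expansion, this changes norms by at most a constant factor.

Given $x_0,y_0$, choose $\mathbf e,\mathbf f$ representing them. The \emph{adapted charts} are $\tilde x=\mathbf e+v+(|v|^2+iz)\mathbf f$ and $\tilde y=\mathbf f+v'+(|v'|^2+iz')\mathbf e$. Up to a function of $x$ and a function of $y$,
\begin{equation}\label{e:phase}
\Phi=\log\big|1-2v\cdot\bar v'+(|v|^2+iz)(|v'|^2-iz')\big|.
\end{equation}
The \emph{bracket} of two linear forms $\lambda=\Re(v\cdot\bar\xi)+\zeta z$ and $\lambda'=\Re(v'\cdot\bar\xi')+\zeta'z'$ is $\vartheta=\zeta\zeta'-\frac12\Re(\xi\cdot\bar\xi')$.

\begin{lemm}\label{l:euclid}
Let $\eps>0$ be fixed, $\omega\leq h^{1/2}$, and $R=h^{1-\eps}/\omega\leq h^{1/3}$. For each $(x_0,y_0)\in X\times Y$ choose linear forms in the adapted charts and sets $X_1,Y_1\subset\rr$ with
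$$
\lambda(X[2\omega]\cap B[x_0,CR])\subset X_1,\qquad\lambda'(Y[2\omega]\cap B[y_0,CR])\subset Y_1.
$$
Then $\|X[\omega],Y[\omega]\|\leq C\sup\|\one_{X_1}\one_{Y_1}(-h\vartheta D)\|_{L^2(\rr)\to L^2(\rr)}+O(h^\infty)$.
\end{lemm}
\begin{proof}
Replace the indicator functions by majorants which are smooth at scale $\omega$, and use partitions of unity at scale $R$ in both variables. For two resulting pieces, $T^*T'$ vanishes unless their $x$-cells are neighbors. It is negligible unless their $y$-cells are neighbors, since by~\eqref{e:grad} each integration by parts gains $h/(\omega R)=h^\eps$. The same holds for $T'T^*$. By the Cotlar--Stein lemma it suffices to bound one piece.

On a piece, \eqref{e:phase} equals $zz'-2\Re v\cdot\bar v'+O(R^3)$, and the error is removable. What is left is a bounded multiple of a unitary Fourier transform. It turns $\lambda'$ into $-hD_V$ for a constant vector field $V$ with $\lambda(V)=\vartheta$. Restricting to the lines in direction $V$ finishes the proof.
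\end{proof}

\begin{lemm}\label{l:chains}
Fix $0<\kappa\leq\frac12$ and put $r=h^{(1+\kappa)/2}$, $R=h^{(1-\kappa)/2}$. Suppose that the parts of $X$ and of $Y$ within $R$ of any chain can each be covered by $\mathfrak c$ balls of radius $R$. Then
\begin{equation}\label{e:cells}
\|X,Y\|\lessapprox\mathfrak c\sup_{x_0\in X,\,y_0\in Y}\|X(Cr)\cap B(x_0,CR),Y(Cr)\cap B(y_0,CR)\|+O(h^\infty).
\end{equation}
If $X'\subset B(x_0,CR)$ and $Y'\subset B(y_0,CR)$ meet each vertical line of the adapted charts in length at most $\mathfrak l$, and have projections $X_*,Y_*\subset\cc^{n-1}$, then
\begin{equation}\label{e:cell}
\|X',Y'\|\leq Ch^{-1/2}\,\mathfrak l\,\|\one_{X_*}\one_{Y_*}(hD/2)\|.
\end{equation}
\end{lemm}
\begin{proof}
Replace $\one_X$ by a majorant supported in $X(Cr)$, built from cutoffs in $\langle\hat x,\hat x_i\rangle/r^2$ for an $r$-net $\{x_i\}$. Its horizontal derivatives of order $j$ are $O(r^{-j})$. Do the same for $Y$. Split the kernel by a partition of unity at scale $h^{-\eps}R$ on the manifold of chains, evaluated at the chain through $x$ and $y$.

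For two pieces which are not neighbors, the phase $\Psi(x)=\Phi(x,y)-\Phi(x,y')$ of $T^*T'$ has horizontal gradient $|\nabla_H\Psi|\geq ch^{-\eps}R$, by Section~\ref{s:models}. Each integration by parts along $\nabla_H\Psi/|\nabla_H\Psi|^2$ gains $h^{1+\eps}/(Rr)=h^\eps$. The same holds for $T'T^*$, so it suffices to bound one piece.

Take charts in which its chain is the vertical axis. The partition function is smooth in the variables $z,z'$ and $h^\eps v/R$, $h^\eps v'/R$, so it can be removed. The two sets are then covered by $Ch^{-C\eps}\mathfrak c$ balls of radius $CR$. A block matrix with $q$ rows and $q'$ columns has norm at most $\sqrt{qq'}$ times that of its largest block. As $\eps$ is arbitrary, this proves~\eqref{e:cells}.

On a pair of balls, \eqref{e:phase} equals $-2\Re v\cdot\bar v'+O(R^4)$, and the error is removable because $R^4\leq h$. The remaining kernel does not depend on $z,z'$. The Cauchy--Schwarz inequality in these variables gives~\eqref{e:cell}.
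\end{proof}

\subsection{Long stays}
Let $u,u'\in\cc^{1+n}$. In adapted charts put $A=\langle\mathbf f,u\rangle$ and $A'=\langle\mathbf e,u'\rangle$, and let $u_*,u'_*$ be the components in $\cc^{n-1}$. For $|\alpha|=|\alpha'|=1$, the linear parts of $\Re(\alpha\langle\tilde x,u\rangle)$ and $\Re(\alpha'\langle\tilde y,u'\rangle)$ have bracket
\begin{equation}\label{e:bracket}
\vartheta=\Im(\alpha A)\Im(\alpha'A')-2\Re(\bar\alpha\alpha'\,u_*\cdot\bar u_*').
\end{equation}
Suppose that $h^{0.65}\leq\omega_1,\omega_2\leq h^{1/2}$. Suppose also that for each pair of base points there are $u,u'$ of Euclidean norm $\lessapprox1$ with $|\langle\hat x,u\rangle|\lessapprox\omega_1$ on $X$ and $|\langle\hat y,u'\rangle|\lessapprox\omega_2$ on $Y$, and $\alpha,\alpha'$ with $|\vartheta|\gtrapprox\vartheta_0$. Apply Lemma~\ref{l:euclid} with $\omega=\min(\omega_1,\omega_2)$. Since $R^2\leq\omega$, we can take for $X_1,Y_1$ intervals of lengths $\lessapprox\omega_1$ and $\lessapprox\omega_2$. The Hilbert--Schmidt bound gives
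\begin{equation}\label{e:slabs}
\|X[\omega],Y[\omega]\|\lessapprox\big(\omega_1\omega_2/(h\vartheta_0)\big)^{1/2}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:pattern}(a)]
Let an interval of $\mc I$ contain $[t_0-1-2\eta,t_0+1+2\eta]$, with $\eta>0$ small, and cut at $t_0$. By (P1) and (P2) there is $N\in\mc F$ with $|\Pi_N\hat x|,|\Pi_N\hat y|\leq h^{1/2+\eta}$ on $X$ and $Y$. Take a unit vector $u=u'\in N^\perp$ and $\alpha=\alpha'=1$. Then $A,A'\to0$ and $2|u_*|^2\to1$, so $\vartheta\to-1$. Now~\eqref{e:slabs} is $\lessapprox h^\eta$, contrary to~\eqref{e:A}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:pattern}(b)]
Put $q=d-a$ and cut at $t_0=(a+d)/2$. By (P2), after splitting $X$ and $Y$ into $\lessapprox1$ pieces, the subspaces $N,N'$ belonging to $(a,b)$ and $(c,d)$ are fixed. If one of $b-d$, $a-c$ exceeds $1$, then (P1) gives
$$
|\Pi_N\hat x|\lessapprox\omega_1=h^{1/2+q/4+\eta_1},\qquad|\Pi_{N'}\hat y|\lessapprox\omega_2=h^{1/2+q/4+\eta_2},
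$$
with $\eta_1,\eta_2\geq0$ small and not both zero. Note that $\frac12+\frac q4\leq\frac58<0.65$. Take for $u,u'$ the unit vectors along $\Pi_N\hat y_0$ and $\Pi_{N'}\hat x_0$. By (P2), $|A|,|A'|\gtrapprox h^{q/4}$.

Choose $\alpha,\alpha'$ so that $\alpha A$ and $\alpha'A'$ are imaginary. Multiplying both by $i$ removes the first term of~\eqref{e:bracket} and preserves the second. So one of the two choices has $|\vartheta|\geq\frac12|AA'|\gtrapprox h^{q/2}$. Then~\eqref{e:slabs} is $\lessapprox h^{(\eta_1+\eta_2)/2}$, contrary to~\eqref{e:A}.
\end{proof}

\subsection{The fast direction}
\begin{proof}[Proof of Theorem~\ref{t:pattern}(c)]
Suppose that (c) fails on a set of positive measure. Around a density point of a suitable subset we find arbitrarily short intervals $W$ with the following three properties.
\begin{itemize}
\item Either $W+1$ lies in a fixed compact part of one of the intervals defining $\mathsf A$, or its left endpoint is in $\mathsf Z$.
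\item Either $W$ lies in a fixed compact part of one of the intervals defining $\mathsf D$, or its right endpoint is in $\mathsf Z$.
\item If the second alternative holds both times, then $\int_W\phi_\infty+\int_{W+1}\phi_\infty>0$.
\end{itemize}
Let $|W|=2\eta$, and cut halfway between the centers of $W$ and $W+1$. For both $X$ and $Y$ the relevant times form the window $V=[(\frac12-\eta)\ell,(\frac12+\eta)\ell]$.

Apply Lemma~\ref{l:euclid} with $\omega=h^{1/2+\eta}$, $R=h^{1/2-2\eta}$, $\lambda=z$ and $\lambda'=z'$. It suffices to bound $\|\one_{X_1[C\omega]}\one_{Y_1[C\omega]}(-hD)\|$, where now $X_1,Y_1$ are the vertical coordinates of the points of $X\cap B[x_0,CR]$ and $Y\cap B[y_0,CR]$. After rescaling, this is the norm in Proposition~\ref{p:line} with $m=\lfloor4\eta\ell\rfloor$. An index $j$ corresponds to the time $t=(\frac12-\eta)\ell+j/2$ for $X$ and to the time $\ell-t$ for $Y$. Time $t$ corresponds to the vertical scale $e^{-2t}$.

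\emph{The set of scales.} Let $L$ be large. We attach an itinerary to each $x\in X$, and symmetrically to each $y\in Y$. Call a time in $V$ \emph{marked} if it is free or lies in the first half of a block.

In the first alternative we use the single block given by (P1), cut at $(1-4\eta)\ell$. It starts after $c\ell$, with $c>0$ independent of $\eta$. So for small $\eta$ its first half contains $V$.

In the second alternative we use the $L$-itinerary in the window $[\ell/4,(1-4\eta)\ell]$. By (P1), a stay containing the left endpoint of $V$ begins or ends within $o(\ell)$ of that point. So at least half of the part of $V$ covered by blocks is marked, up to $o(\ell)$. By (S3), the free part of $V$ has measure at least $\int_V\phi_x-O(\ell/L)$. By (P3) the marked times have measure at least
$$
\tfrac12|V|+\tfrac\ell2\int_{W+1}\phi_\infty-O(\ell/L)-o(\ell).
$$
Moreover, the free times of $V$ lie in no stay of length at least $L$, with $O(\ell/L)+o(\ell)$ exceptions.

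For a pair of itineraries let $S$ be the set of indices marked on both sides. In all cases $|S|\geq\theta m$, with $\theta>0$ independent of large $L$.

\emph{Porosity.} Restrict $X$ to one itinerary. Let $[a,b]$ be a block and $a\leq t\leq\frac12(a+b)-C$. The points of $X\cap B[x_0,CR]$ whose $z$-coordinate is within $3e^{-2t}$ of a given one lie in a ball of radius $O(e^{-t})$. By (S2) they involve $O(1)$ subspaces. As $|v|\leq CR\leq Ce^{-b}$, we have $|v_0|\leq Ce^{-a}$ in~\eqref{e:tube}, and each subspace confines $z$ to an interval of length $O(e^{-a-b})$. So $X_1$ is porous at scale $e^{-2t}$, with a fixed constant.

If instead $t\in V$ lies in no stay of $x$ of length at least $L'$, then (S3) and Lemma~\ref{l:holes} apply. By~\eqref{e:chart} and $R^2=o(e^{-2t})$, the set $X_1$ is $\nu(L')$-porous at this point at scale $e^{-2t}$.

\emph{The choice of $L$.} Fix an integer $K\geq20/\theta$. Choose large $L_1<\dots<L_{2K+2}$ successively, as follows. Let $\beta_i$ be given by Proposition~\ref{p:line} for $\theta$ and the porosity constants obtained with $L'=L_i$. Take $L=L_{i+1}$ so large that there are at most $e^{\beta_im/2}$ pairs of itineraries, by~\eqref{e:entropy}, and that the $O(\ell/L)$ exceptional indices above number less than $\theta m/10$.

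Call $i$ \emph{bad} for a point if more than $m/K$ of the times lie in one of its stays of length at least $L_i$ but in none of length at least $L_{i+1}$. Each point has fewer than $K$ bad values. Split $X$ and $Y$ into $O(1)$ pieces according to these values. For each pair of pieces choose $i\leq2K+1$ bad for neither, and split further by the itineraries with $L=L_{i+1}$. At each point, porosity now fails for at most $\theta m/20+\theta m/10+o(m)\leq|S|/5$ indices of $S$. Proposition~\ref{p:line} and summation over the itineraries give the bound $Ce^{-\beta_im/2}$, contrary to~\eqref{e:A}.
\end{proof}

\subsection{The slow directions}
Suppose that $\phi_\infty=0$ almost everywhere on $t_0+W$, for a bounded interval $W\subset[0,\infty)$. By (P3) and (S3) there is a sequence $L\to\infty$ such that, uniformly in $x\in X$, stays of length at least $L$ cover $\ell W$ up to measure $o(\ell)$. We use $L$-itineraries for such a sequence. They have $o(\ell)$ blocks, and there are $\lessapprox1$ of them by~\eqref{e:entropy}. So we may split our sets according to them.

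\begin{proof}[Proof of Theorem~\ref{t:pattern}(d)]
Cut at $t_0$ and apply Lemma~\ref{l:chains} to the sets in~\eqref{e:A}. In the window $[C,(1-\kappa)\ell]$ the free length is at most $\kappa\ell+o(\ell)$. This is trivial for $\kappa=\frac12$. Otherwise $t_0\pm\kappa\in\mathsf Z$, so the stays which start before the window end by time $\kappa\ell+o(\ell)$. Use Lemma~\ref{l:sections}(1) in a chart where the given chain is vertical. It gives
$$
\mathfrak c\lessapprox e^{(1-\kappa)\ell+\kappa\ell}=h^{-1/2}.
$$
By (P1), every point of $X$ and $Y$ has a stay with endpoints $(1\mp\kappa)\ell+o(\ell)$. In a ball of radius $CR$ these involve $\lessapprox1$ subspaces, and we fix one on each side. By Lemma~\ref{l:tube}, the thickened sets in~\eqref{e:cells} then have $\mathfrak l\lessapprox h$. Their projections lie within distance $\lessapprox r$ of spheres of radius $\lessapprox R$. By~\eqref{e:bessel}, the last norm in~\eqref{e:cell} is $\lessapprox\big((r/h)^2rR\big)^{1/4}=h^{\kappa/4}$. So the left-hand side of~\eqref{e:A} is
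$$
\lessapprox h^{-1/2}\cdot h^{-1/2}\cdot h\cdot h^{\kappa/4}=h^{\kappa/4},
$$
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:pattern}(e)]
Suppose that $\mc I$ is empty and $\phi_\infty=0$ almost everywhere. By (P1), at every cut the stays starting before time $2\ell$ have length $o(\ell)$. So the free length is $o(\ell)$ in every window used below. Cut at $0$ and apply Lemma~\ref{l:chains} with $\kappa=\frac12$ to the sets in~\eqref{e:B}. We use Lemma~\ref{l:sections} three times.
\begin{itemize}
\item The window $[\ell,\frac32\ell]$, at the cuts $\mp\frac32$, shows that both numbers $\mathfrak m$ in~\eqref{e:B} are $\lessapprox h^{-1/4}$.
\item The window $[C,\frac12\ell]$ gives $\mathfrak c\lessapprox h^{-1/4}$.
\item The window $[\frac12\ell,\frac32\ell]$, in the adapted charts, splits the part of $X$ or $Y$ in a ball of radius $CR$ into $\lessapprox h^{-1/2}$ sections.
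\end{itemize}
Thicken two sections by $h^{3/4-o(1)}$. By Lemma~\ref{l:sections}(1) they have $\mathfrak l\lessapprox h^{3/2}$. By Lemma~\ref{l:sections}(2), their projections satisfy the hypotheses of Proposition~\ref{p:spheres} after rescaling, with $m=\ell+O(1)$ and $J,F=o(\ell)$. So the last norm in~\eqref{e:cell} is $\lessapprox e^{-\ell/8}=h^{1/16}$. We sum over the sections by the block matrix bound. The left-hand side of~\eqref{e:B} is then
$$
\lessapprox h^{-1/4}\cdot h^{-1/4}\cdot h^{-1/2}\cdot\big(h^{-1/2}h^{3/2}h^{1/16}\big)=h^{1/16},
$$
a contradiction.
\end{proof}

\appendix
\section{Chains in the limit set}\label{s:ratner}

We prove Proposition~\ref{p:family}. For complete chains it is a consequence of~\cite{LeOh}. We need arcs, and give an argument by linearization in the manner of Dani--Margulis~\cite{DaMa}.

Let $H\subset G$ be the copy of $\mathrm{SU}(1,1)$ acting on a complex geodesic through $o$. Let $A$ be a diagonal subgroup of $H$, and $U$ a unipotent subgroup normalized by $A$. We use two theorems, both valid for any discrete $\Gamma$. An $AU$-invariant probability measure on $\Gamma\backslash G$ is $H$-invariant (Mozes~\cite{Mo}). An ergodic $H$-invariant probability measure is the invariant measure on a closed orbit of a closed connected subgroup $H'\supset H$ (Ratner~\cite{Ra}).

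Call a complex subspace \emph{periodic} if its stabilizer in $\Gamma$ acts cocompactly on it. Its $\Gamma$-orbit is then locally finite. Its boundary lies in $\Lambda\neq\sph$, so it is proper. It is spanned by fixed points of elements of $\Gamma$, so there are at most countably many orbits $\mc N_1,\mc N_2,\dots$ of periodic subspaces.

Suppose that no finite union of these orbits has the required property. Then for each $j$ there is an arc of a chain in $\Lambda$ which lies in the boundary of no member of $\mc N_1\cup\dots\cup\mc N_j$. Each such boundary meets the arc in at most one point. So we can pick an interior point $\xi$ of the arc which avoids all of them. In the complex geodesic spanned by the arc, the sufficiently deep horocycles centered at $\xi$ lie in the convex hull of $\Lambda$. Their frames form $U$-orbits in a fixed compact set $\Omega\subset\Gamma\backslash G$.

Such a horocycle has the form $p(r)=p+ir\langle p,\hat\xi\rangle\hat\xi$. For $N\in\mc N_i$ with $i\leq j$, the function $|\Pi_Np(r)|^2$ is a nonnegative polynomial of degree exactly two. Let $I_N\supset I_N^\eps$ be the intervals where it is less than $1$ and less than $\eps^2$, with $\eps<\frac12$. They are concentric and $|I_N^\eps|\leq\eps|I_N|$. For large $T$ no $I_N$ contains $[0,T]$, and then $|I_N^\eps\cap[0,T]|\leq4\eps|I_N\cap[0,T]|$. The intervals $I_N$, $N\in\mc N_i$, have overlap bounded in terms of $i$. So every limit of averages along the horocycle gives mass at most $C_i\eps$ to the open set of frames whose base point $p$ has $|\Pi_Np|<\eps$ for some $N\in\mc N_i$.

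The same bound holds for the translates of such a limit by $A$ towards deeper horocycles. Averaging these translates gives an $AU$-invariant probability measure on $\Omega$ with this bound for $i\leq j$. Letting $j\to\infty$, we obtain an $H$-invariant probability measure which gives no mass to the frames over any periodic subspace.

One of its ergodic components has the same property, and is supported on a compact orbit $\Gamma gH'$. The group $H'$ fixes no point of $\hh\cup\sph$, since $H$ does not. So it acts transitively on a totally geodesic subspace~\cite[Section~4.4]{ChGr}. The boundary of this subspace contains the limit set of $H$, which is a chain. Hence the subspace is complex and contains $o$. Thus $gH'o$ is periodic, a contradiction.\qed

\end{document}
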